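\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm, thmtools, thm-restate}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist[itemize]{leftmargin=*, noitemsep}
\setlist[enumerate]{leftmargin=*, noitemsep}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\DeclareMathOperator{\lk}{lk}
\newcommand{\rev}[1]{\overline{#1}}

\title{Unimodal sequences of Pachner moves exist in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
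Pachner's theorem relates any two triangulations of a closed PL manifold by bistellar flips, but it gives no control over the order in which the different kinds of flip occur.
We prove that the sequence can always be chosen to be unimodal: the triangulation first grows, and afterwards never grows again.
This holds in every dimension, needs no moves other than bistellar flips, and keeps every intermediate triangulation simplicial.
More generally, for any given $t$, all flips of index at most $t$ can be made to precede all flips of larger index.
In dimension three we obtain the simplicial counterpart of a conjecture of Burton and He.
We also deduce that any finitely many triangulations of a closed manifold have a common enlargement, and that the $k$-skeleton of any PL sphere is contained in a $(k+1)$-stellated sphere of the same dimension.
\end{abstract}

\paragraph{Keywords} PL topology, triangulations, Pachner moves, bistellar flips, shellings, stellated spheres

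\section{Introduction}\label{sec:intro}

When do two triangulations describe the same piecewise linear (PL) manifold?
Pachner~\cite{Pachner1991} answered this question using a finite list of local moves, and his answer is used in two ways.
\begin{itemize}
\item To tell manifolds apart, we look for quantities that the moves preserve. State sums such as the Turaev-Viro invariants~\cite{TuraevViro1992} can be shown to be invariants in this way.
\item To recognise that two manifolds agree, we search for a sequence of moves from one triangulation to the other~\cite{BjornerLutz2000}.
\end{itemize}
For both purposes, we would like to know what such a sequence can be assumed to look like.
In general we cannot avoid making the triangulation larger along the way, so the best that we can hope for is that its size rises once and falls once.
This paper shows that this can always be arranged.

\subsection{Pachner moves on triangulations}\label{subsec:introMoves}

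Throughout, triangulations are simplicial complexes, and the \textbf{size} of an $n$-dimensional triangulation is its number of $n$-simplices.
There are $n+1$ kinds of \textbf{Pachner move} (or \textbf{bistellar flip}) in dimension $n$.
For $0\leqslant i\leqslant n$, a move of \textbf{index} $i$ finds $i+1$ facets of an $(n+1)$-simplex inside the triangulation, and replaces them with the other $n+1-i$ facets.
Doing so creates an $i$-dimensional face and destroys an $(n-i)$-dimensional face.
In dimension three, for instance:
\begin{itemize}
\item the indices $0$ and $1$ give the \textbf{1-4} and \textbf{2-3 moves}, which increase the size; and
\item the indices $2$ and $3$ give the \textbf{3-2} and \textbf{4-1 moves}, which decrease it.
\end{itemize}
In general the size changes by $n-2i$, and the inverse of a move of index $i$ has index $n-i$.
When $n$ is even, the moves of index $n/2$ leave the size unchanged.

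\subsection{Unimodal sequences}\label{subsec:introUnimodal}

Following Burton and He~\cite{BurtonHe}, we call a sequence of moves \textbf{unimodal} if it consists of:
\begin{itemize}
\item an \textbf{ascent}, in which every move increases the size; followed by
\item a \textbf{descent}, in which no move increases the size.
\end{itemize}
For Pachner moves in odd dimensions, every move of the descent strictly decreases the size.

Burton and He work with generalised triangulations of $3$-manifolds, in which faces of a single tetrahedron may be identified.
They conjecture that unimodal sequences of 2-3 and 3-2 moves always exist, and they prove a variant in which the descent uses 2-0 moves, which are not Pachner moves.
The underlying question makes sense for Pachner's theorem itself, in any dimension.

Our main result (Theorem~\ref{thm:unimodal}) answers this question: \emph{any two triangulations of a closed PL manifold, of any dimension, are connected by a unimodal sequence of Pachner moves}.
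It is a special case of a rearrangement theorem (Theorem~\ref{thm:sorted}), which says that for any threshold $t$ we can put all moves of index at most $t$ before all moves of larger index.
This is a combinatorial counterpart of the rearrangement of critical points of a Morse function~\cite{Milnor1965}.
Both theorems have versions for manifolds with boundary.
We prove them in Section~\ref{sec:unimodal}, and draw some consequences in Section~\ref{sec:consequences}.

In dimension three, we obtain an ascent by 1-4 and 2-3 moves followed by a descent by 3-2 and 4-1 moves.
For simplicial complexes the 1-4 and 4-1 moves are indispensable, since there is a simplicial $3$-sphere that admits no 2-3 or 3-2 move at all~\cite{DFM2004}.
Thus, this is the form that the conjecture of Burton and He takes for simplicial complexes.
It does not formally imply their original statement about generalised triangulations, which we do not address here.

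Several earlier results are closely related to ours, or contribute ideas to the proof.
\begin{itemize}
\item Our overall plan is that of Burton and He~\cite{BurtonHe}: replace the last misplaced move with a gadget, carry the gadget past the later moves, and then dismantle it.
Their gadget is Matveev's arch~\cite{Matveev2007}, which is specific to dimension three; they also point to earlier work of Makovetskii~\cite{Makovetskii1999} with a larger set of moves.
We use a different gadget, and dismantle it by induction on the threshold.
\item Faber and Murphy~\cite{FaberMurphy} show, in every dimension, that all vertex insertions can be done first and all vertex deletions last; for surfaces, see also Negami~\cite{Negami1994}.
This gives the extreme thresholds $t=0$ and $t=n-1$, and gives them simultaneously.
We are not aware of a published result for any threshold in between.
\item Adiprasito and Pak~\cite{AdiprasitoPak} prove Alexander's conjecture that PL homeomorphic complexes have a common iterated stellar subdivision.
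This is the analogue of Theorem~\ref{thm:unimodal} for stellar moves.
It does not supply an ascent by Pachner moves: when $n\geqslant3$, an ascent never removes an edge, so it cannot subdivide one.
\item The idea of treating a sequence of moves as a shelling of a cobordism, and modifying it by stellar subdivisions, is due to Pachner~\cite{Pachner1991} and to Izmestiev, Klee and Novik~\cite{IKN2017}.
The material of Section~\ref{subsec:clean} is essentially theirs, and rests on the fact that stellar subdivision preserves shellability~\cite{ProvanBillera1980}.
We include proofs of the versions that we need.
\end{itemize}

\section{Preliminaries}\label{sec:prelims}

\subsection{Triangulations}\label{subsec:tri}

A \textbf{simplex} is a finite set of vertices, and a \textbf{complex} is a finite abstract simplicial complex.
We write unions of disjoint simplices by juxtaposition, and do not distinguish a vertex $p$ from the simplex $\{p\}$; thus, $p\alpha\beta$ means $\{p\}\cup\alpha\cup\beta$.
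We write $E-v$ for $E\setminus\{v\}$, and $\partial E$ for the complex of proper faces of $E$.

The \textbf{void complex} has no faces. It differs from the complex $\{\varnothing\}$, which we regard as the sphere of dimension $-1$.
The \textbf{link} $\lk_X\varphi$ consists of the simplices $\gamma$ disjoint from $\varphi$ such that $\varphi\gamma\in X$.
In particular, this link is void exactly when $\varphi\notin X$.

An $n$-dimensional \textbf{triangulation} is a combinatorial manifold: a non-void pure $n$-dimensional complex $X$ in which every vertex link is a PL $(n-1)$-sphere or a PL $(n-1)$-ball.
The link of any non-empty face is then a PL sphere or ball, and it is a ball exactly when the face lies in the boundary $\partial X$.
We call $X$ \textbf{closed} if it has no boundary.
Its $n$-simplices are its \textbf{facets}, and we usually describe a change to $X$ by saying what happens to these.
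For background, see~\cite{Lickorish1999}.

Whenever a construction introduces \textbf{new} vertices, we choose them to be different from every vertex that was in use beforehand.

\subsection{Moves on triangulations}\label{subsec:moves}

Let $E$ be an $(n+1)$-simplex, partitioned into two faces $\tau(E)$ and $\sigma(E)$.
We call $E-v$ a \textbf{lower facet} of $E$ if $v\in\tau(E)$, and an \textbf{upper facet} if $v\in\sigma(E)$.

\begin{definition}\label{def:move}
Suppose that $\tau(E)$ and $\sigma(E)$ are non-empty.
The \textbf{Pachner move} $E$ applies to an $n$-dimensional triangulation $X$ if all lower facets of $E$ belong to $X$, and $\tau(E)\notin X$.
It replaces the lower facets with the upper facets.
We say that it \textbf{creates} $\tau(E)$ and \textbf{destroys} $\sigma(E)$, and that its \textbf{index} is $|\tau(E)|-1$.
\end{definition}

In this situation the link of $\sigma(E)$ contains the sphere $\partial\tau(E)$, which has full dimension, so it equals this sphere.
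Hence Definition~\ref{def:move} agrees with the usual one.
The faces gained are the proper faces of $E$ that contain $\tau(E)$, and the faces lost are the proper faces of $E$ that contain $\sigma(E)$.
The boundary and the PL homeomorphism type do not change.

To describe what happens in links, we also allow two \textbf{degenerate moves}.
If $\tau(E)=\varnothing$ then $E$ turns the void complex into $\partial E$, and if $\sigma(E)=\varnothing$ then $E$ turns $\partial E$ into the void complex.
The unqualified word ``move'' includes these, but ``Pachner move'' does not.

The only substantial result that we use without proof is the following; see also~\cite[Theorem~5.9]{Lickorish1999}.

\begin{theorem}[Pachner~\cite{Pachner1991}]\label{thm:Pachner}
If $A$ and $B$ are PL homeomorphic closed triangulations, then some sequence of Pachner moves takes $A$ to a triangulation isomorphic to $B$.
\end{theorem}

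\begin{notation}\label{notn:AB}
Let $A$ and $B$ be $n$-dimensional triangulations that satisfy one of the following conditions:
\begin{itemize}
\item $A$ and $B$ are closed and PL homeomorphic; or
\item $A$ and $B$ have non-empty boundary and are related by Pachner moves, and every face of $A$ whose vertices all lie in $\partial A$ is itself in $\partial A$.
\end{itemize}
A \textbf{copy} of $B$ is a triangulation obtained from $B$ by renaming vertices that are not in $\partial B$.
\end{notation}

\subsection{Clean sequences}\label{subsec:clean}

Let $w=(E_1,\ldots,E_r)$ be a sequence of moves, where $E_j$ takes $X_{j-1}$ to $X_j$.
Its \textbf{ends} are $X_0$ and $X_r$, and its \textbf{trace} is the complex consisting of $X_0$ and all faces of $E_1,\ldots,E_r$.
We write $\rev{w}$ for the reverse sequence, in which $\tau$ and $\sigma$ exchange roles; it has the same trace.
We write $w\cdot w'$ for a concatenation.

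\begin{definition}\label{def:clean}
The sequence $w$ is \textbf{clean} if, for each $j$, the created face $\tau(E_j)$ is not a face of $X_0$ or of any earlier $E_i$.
\end{definition}

So, to check that a list of moves is a clean sequence, we need only check two things for each move: its lower facets are present, and the face that it creates has not occurred before.

\begin{observation}\label{obs:clean}
Let $w$ be a clean sequence from $X$ to $Y$.
\begin{enumerate}[label=(\alph*)]
\item\label{clean:faces} Each face of the trace that is not in $X$ contains a created face. Each face of the trace that is not in $Y$ contains a destroyed face.
\item\label{clean:reverse} A destroyed face never occurs again. In other words, $\rev{w}$ is clean.
\item\label{clean:link} Let $\varphi$ be a face of $X$ or a proper face of some move of $w$. For each move $E$ that contains $\varphi$, consider $E\setminus\varphi$, with created face $\tau(E)\setminus\varphi$. These form a clean sequence from $\lk_X\varphi$ to $\lk_Y\varphi$, which we call the \textbf{link sequence} of $\varphi$.
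\end{enumerate}
\end{observation}

\begin{proof}
Any face of $E_j$ that does not contain $\tau(E_j)$ lies in $X_{j-1}$.
Applying this to the first move that contains a given face proves the first half of~\ref{clean:faces}, and applying it to $\rev{w}$ proves the second half.

For~\ref{clean:reverse}, suppose that $\sigma(E_j)\subseteq E_l$, where $l>j$ is as small as possible.
Then $\sigma(E_j)\notin X_{l-1}$, so $\tau(E_l)\subseteq\sigma(E_j)\subseteq E_j$, which contradicts cleanness.

For~\ref{clean:link}, the link of $\varphi$ changes only at moves $E\supseteq\varphi$, and then it changes by the move $E\setminus\varphi$.
If $\tau(E)\setminus\varphi$ had occurred earlier in the link sequence, then $\tau(E)$ would have occurred earlier in $w$.
\end{proof}

For a simplex $E\supseteq\varphi$ and a new vertex $q$, the \textbf{stellar subdivision} at $\varphi$ replaces $E$ with the simplices $E_v=q(E-v)$, where $v\in\varphi$.
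Simplices that do not contain $\varphi$ are unchanged.

\begin{lemma}\label{lem:subdivide}
Let $w$ be a clean sequence, and let $\varphi$ be a non-empty face of its trace that belongs to neither end.
After stellar subdivision at $\varphi$, the simplices of $w$ can be arranged into a clean sequence with the same ends.
If $w$ consists of Pachner moves, then so does this sequence.
\end{lemma}

\begin{proof}
Keep the moves that do not contain $\varphi$.
For each move $E\supseteq\varphi$, write $\tau=\tau(E)$, and order $\varphi$ so that the vertices of $\tau\cap\varphi$ come first.
Replace $E$ with the block of moves $E_v$ in this order, where $\tau(E_v)$ consists of:
\begin{itemize}
\item the vertices of $\tau\setminus\varphi$;
\item the vertices of $\varphi$ that precede $v$; and
\item the vertex $q$, if $v\in\tau$.
\end{itemize}
For $u$ preceding $v$, the common facet of $E_u$ and $E_v$ is upper in $E_u$ and lower in $E_v$.
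The remaining lower facets in the block are exactly the lower facets of $E$ after subdivision, and likewise for upper facets.
Thus, the block takes the subdivision of $X_{j-1}$ to the subdivision of $X_j$, where $E=E_j$.
The two ends are not affected by the subdivision.

It remains to check that the created faces have not occurred before.
A face of the subdivided trace that avoids $q$ is a face of the original trace, and it occurs no earlier than it did originally.
This deals with the moves that we kept.
The face $\tau(E_v)$ is not contained in $E_u$ for any $u$ preceding $v$, because it contains $u$.
If $v\notin\tau$, then $\tau(E_v)$ contains $\tau$, so it does not occur before the block.
If $v\in\tau$, then $\tau(E_v)$ contains $q$ and $\tau\setminus\varphi$; an occurrence before the block would then give an earlier move of $w$ containing $\varphi\cup\tau$, which is impossible.

Finally, $\tau(E_v)$ is empty only if $\tau$ is empty and $v$ is first, and $\sigma(E_v)$ is empty only if $\sigma(E)$ is empty and $v$ is last.
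\end{proof}

A \textbf{filling} of a sphere $L$ is a clean sequence from $L$ to the void complex in which every created face contains a new vertex.

\begin{observation}\label{obs:filling}
Suppose that there is a clean sequence of moves from a sphere $L$ to the void complex.
\begin{enumerate}[label=(\alph*)]
\item\label{fill:exists} The sphere $L$ has a filling $C$.
\item\label{fill:remove} If $L=\lk_X\varphi$ for a non-empty face $\varphi$ of a triangulation $X$, then the simplices $\varphi\ell$ for $\ell\in C$, with $\tau(\varphi\ell)=\tau(\ell)$, form a clean sequence $\varphi C$ of Pachner moves on $X$.
Each of these moves has index at most $\dim L+1$, creates a face containing a new vertex, and destroys a face containing $\varphi$. The last one destroys $\varphi$ itself.
\end{enumerate}
\end{observation}

\begin{proof}
For~\ref{fill:exists}, as long as the trace has a face outside $L$ that uses only original vertices, apply Lemma~\ref{lem:subdivide} to this face.
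Each application reduces the number of such faces.
For~\ref{fill:remove}, the lower facets are present because the link of $\varphi$ follows the sequence $C$.
Each created face contains a new vertex, so it is not in $X$, and it does not occur in an earlier move because $C$ is clean.
\end{proof}

\begin{lemma}\label{lem:cleanExists}
For $A$ and $B$ as in Notation~\ref{notn:AB}, there is a clean sequence of Pachner moves from $A$ to a copy of $B$.
\end{lemma}

\begin{proof}
We use induction on $n$.
Let $v$ be a vertex of $A$ that is not in $\partial A$, and let $L$ be its link.
By the inductive hypothesis, a clean sequence takes $L$ to the boundary of a simplex $E$; when $n=0$, we already have $L=\partial E$ for a new vertex $E$.
By Observation~\ref{obs:clean}\ref{clean:reverse}, $E$ is not one of the moves used so far, so we can finish with the degenerate move $E$.
Hence $L$ has a filling $C$.
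For a new vertex $v'$, the sequence $vC\cdot\rev{v'C}$ is clean, and its effect is just to rename $v$ as $v'$.
Every face that it creates contains a new vertex.
We can therefore rename all the non-boundary vertices of $A$, one after another, in a single clean sequence.

By Theorem~\ref{thm:Pachner} or by assumption, there is a sequence of Pachner moves from the renamed triangulation to a copy of $B$.
Append these moves one at a time, using a new vertex for each move of index $0$.
Suppose that the next move would create a face $\tau$ that has occurred before.
This face is not in the current triangulation.
It is also not in $A$: otherwise its vertices, which all lie in the current triangulation, would be boundary vertices, and $\tau$ would lie in the unchanging boundary $\partial A$.
So Lemma~\ref{lem:subdivide} removes $\tau$ from the trace without changing the ends, and we can then append the move cleanly.
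\end{proof}

\section{Unimodal sequences of Pachner moves}\label{sec:unimodal}

Call a sequence of Pachner moves \textbf{$t$-sorted} if every move of index at most $t$ comes before every move of index greater than $t$.
The purpose of this section is to prove the following two theorems.

\begin{restatable}{theorem}{thmUnimodal}\label{thm:unimodal}
For $A$ and $B$ as in Notation~\ref{notn:AB}, there is a unimodal sequence of Pachner moves from $A$ to a copy of $B$.
\end{restatable}

\begin{restatable}{theorem}{thmSorted}\label{thm:sorted}
For $A$ and $B$ as in Notation~\ref{notn:AB}, and for every integer $t\geqslant0$, there is a $t$-sorted sequence of Pachner moves from $A$ to a copy of $B$.
\end{restatable}

Our gadget, which we call a growth, is a sequence of moves in which one vertex $p$ absorbs neighbouring facets into its star.
We will show that a growth can be carried past a move of small index, at the cost of becoming longer.
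It then has to be sorted.
Seen in the link of $p$, a growth is a sequence of moves in one dimension lower, with all indices reduced by one, so induction suggests itself.
However, the simplices of this link sequence are actual facets of our triangulation, so we cannot simply swap them for others.
The induction must therefore also tell us how to reach the sorted sequence from the original one, using moves of small index.

\subsection{Refinements and growths}\label{subsec:growth}

We first make this stronger requirement precise.
The moves of a sequence $w$ in dimension $n$ form a set of $(n+1)$-simplices, and we can modify this set by moves of one dimension higher.
Let $G$ be an $(n+2)$-simplex, partitioned into non-empty faces $\tau(G)$ and $\sigma(G)$.
If our set contains all the lower facets of $G$, then the \textbf{exchange} $G$ replaces them with the upper facets.
Its index is $|\tau(G)|-1$.

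\begin{definition}\label{def:refinement}
Let $w$ and $w'$ be clean sequences of Pachner moves with the same ends.
We call $w'$ a \textbf{$k$-refinement} of $w$ if the set of simplices of $w'$ is obtained from that of $w$ by a (possibly empty) series of exchanges $G_1,\ldots,G_m$ such that, for each $j$:
\begin{itemize}
\item the index of $G_j$ is at most $k$;
\item $\tau(G_j)$ contains a new vertex; and
\item $\tau(G_j)$ is not contained in any earlier $G_i$.
\end{itemize}
Here, new vertices are in particular outside the trace of $w$.
\end{definition}

By our convention on new vertices, a $k$-refinement of a $k$-refinement is again a $k$-refinement.
We can also refine one portion of a sequence at a time.

\begin{observation}\label{obs:substitute}
If $w_0\cdot u\cdot w_1$ is a clean sequence of Pachner moves and $u'$ is a $k$-refinement of $u$, then $w_0\cdot u'\cdot w_1$ is a $k$-refinement of $w_0\cdot u\cdot w_1$.
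\end{observation}

\begin{proof}
Only cleanness needs to be checked.
Every face that an exchange $G$ introduces contains $\tau(G)$, and so contains a new vertex.
Hence a face of a move of $u'$ that has no new vertices is a face of a move of $u$.
It follows at once that no face created in $w_1$ occurs in $u'$.

Now suppose that a face $\tau$ created in $u'$ lies in the trace of $w_0$.
Then $\tau$ has no new vertices, so it lies in the trace of $u$.
Since $u'$ is clean, $\tau$ is not in the triangulation at which $u$ and $u'$ start.
By Observation~\ref{obs:clean}\ref{clean:faces}, $\tau$ contains a face created in $u$.
This face then lies in the trace of $w_0$, which contradicts the cleanness of $w_0\cdot u$.
\end{proof}

\begin{definition}\label{def:growth}
Let $p$ be a vertex of a triangulation $X$.
A \textbf{growth at $p$} from $X$ is a clean sequence of Pachner moves, starting at $X$, in which every created face contains $p$.
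\end{definition}

For example, a single move $E$ of positive index is a growth at any vertex of $\tau(E)$.

\begin{observation}\label{obs:growth}
The growths at $p$ from $X$ are exactly the sequences
\[
pR=(p\Delta_1,\ldots,p\Delta_s),\qquad \tau(p\Delta_j)=p\,\tau(\Delta_j),
\]
where $R=(\Delta_1,\ldots,\Delta_s)$ is a clean sequence of Pachner moves on $\lk_Xp$, and every $\Delta_j$ is a facet of $X$.
The effect of $pR$ on $X$ is to delete the facets $\Delta_j$, and to change the link of $p$ according to $R$.
The index of $p\Delta_j$ is one more than the index of $\Delta_j$.
\end{observation}

\begin{proof}
Given a growth, let $R$ be the link sequence of $p$.
No move of $R$ is degenerate, because $p$ is present throughout.
Each $\Delta_j$ is a lower facet of $p\Delta_j$ that avoids $p$.
Since every face gained during a growth contains $p$, the facet $\Delta_j$ was already in $X$.

Conversely, let $R$ be as stated.
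The lower facets of $p\Delta_j$ are $\Delta_j$, which has not yet been deleted, and the cones from $p$ over the lower facets of $\Delta_j$, which are present because the link of $p$ follows $R$.
The face $p\,\tau(\Delta_j)$ has not occurred before, because $R$ is clean.
\end{proof}

The next lemma is the reason for Definition~\ref{def:refinement}: exchanges on a link sequence are genuine Pachner moves on $X$, of the same index.

\begin{lemma}\label{lem:lift}
Let $pR$ be a growth from $X$, and let $R'$ be a $k$-refinement of $R$.
Then $pR$ has a $k$-refinement of the form $V\cdot pR'$, where every move of $V$ has index at most $k$, and $pR'$ is a growth at $p$.
\end{lemma}

\begin{proof}
Let $V=(G_1,\ldots,G_m)$ be the series of exchanges that turns $R$ into $R'$.
The simplices of $R$ are facets of $X$, so we can perform $G_1,\ldots,G_m$ as Pachner moves on $X$.
The conditions in Definition~\ref{def:refinement} say that this is a clean sequence of moves of index at most $k$.
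It ends at the triangulation $X'$ obtained from $X$ by replacing the simplices of $R$ with those of $R'$.

No $G_j$ contains $p$, so $\lk_{X'}p=\lk_Xp$.
By Observation~\ref{obs:growth}, $pR'$ is a growth from $X'$, and it ends at the same triangulation as $pR$.
The faces that it creates contain $p$, so they lie neither in $X$ nor in any $G_j$.
Thus, $V\cdot pR'$ is clean.

Finally, apply to $pR$ the exchanges $pG_1,\ldots,pG_m$, with $\tau(pG_j)=\tau(G_j)$.
The exchange $pG_j$ replaces the cones over the lower facets of $G_j$ with the cones over its upper facets, together with $G_j$ itself.
So these exchanges produce exactly the simplices of $V\cdot pR'$, and they inherit the conditions of Definition~\ref{def:refinement}.
\end{proof}

\subsection{Constructing unimodal sequences}\label{subsec:construct}

We now carry a growth past one move.
The hard case is when this move destroys a face $p\alpha$.
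If $p\alpha$ was itself produced by the growth, then the solution is to subdivide the trace at $p\alpha$, and to perform first all the resulting moves that avoid $p$.
Otherwise, we begin by removing $p\alpha$ and letting the growth restore it.

\begin{lemma}\label{lem:pass}
Let $pR$ be a growth from an $n$-dimensional triangulation $X$, and let $\mu$ be a Pachner move of index $i<n$ such that $pR\cdot\mu$ is a clean sequence.
Then $pR\cdot\mu$ has an $(i+1)$-refinement of the form $V\cdot pR'$, where every move of $V$ has index at most $i$, and $pR'$ is a growth at $p$.
\end{lemma}

\begin{proof}
Let $Y$ be the triangulation at which $pR\cdot\mu$ ends.
If $p\in\tau(\mu)$, then $pR\cdot\mu$ is already a growth, and we take $V$ to be empty.

Suppose that $p\notin\mu$.
The lower facets of $\mu$ avoid $p$ and are present after the growth, so they are facets of $X$ that do not appear in $R$.
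Thus, $\mu$ applies to $X$, and it disturbs neither the link of $p$ nor the simplices of $R$.
By Observation~\ref{obs:growth}, $\mu\cdot pR$ is a sequence from $X$ to $Y$.
It is clean, since the faces created by $pR$ contain $p$ and so are not contained in $\mu$.
No exchanges are needed.

From now on, suppose that $\sigma(\mu)=p\alpha$, and write $\beta=\tau(\mu)$.
We have $|\beta|=i+1$ and $|\alpha|=n-i\geqslant1$.
Let $D$ be the link sequence of $p\alpha$ in $pR\cdot\mu$.
This is a clean sequence of $i$-simplices from $L=\lk_X(p\alpha)$ to the void complex, and its last move is $\beta$.
In particular, $L$ is either void or an $(i-1)$-sphere.

\medskip\noindent\emph{Step 1: Remove $p\alpha$ from the initial triangulation.}
If $L$ is void, let $C$ be the empty sequence; otherwise, let $C$ be a filling of $L$, which exists by Observation~\ref{obs:filling}\ref{fill:exists}.
By Observation~\ref{obs:filling}\ref{fill:remove}, $V_1=p\alpha C$ is a clean sequence of moves of index at most $i$, from $X$ to a triangulation $X_1$ that does not contain $p\alpha$.

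Every face created by $\rev{V_1}$ contains $p\alpha$, so $\rev{V_1}$ is a growth at $p$ from $X_1$ to $X$.
Moreover, $\rev{V_1}\cdot pR\cdot\mu$ is clean.
Indeed, the faces created by $pR\cdot\mu$ lie outside $X$ and have no new vertices, whereas every face of the trace of $V_1$ outside $X$ has a new vertex.
We may therefore write $\rev{V_1}\cdot pR=pR_1$, a growth from $X_1$.

The link sequence of $p\alpha$ in $pR_1\cdot\mu$ is
\[
N=\rev{C}\cdot D=(\ell_1,\ldots,\ell_r),\qquad \ell_r=\beta.
\]
It is clean, and both of its ends are void.
Its only degenerate moves are the first and the last, so $|\tau(\ell_j)|\leqslant i$ for $j<r$.
The simplices of $R_1$ that contain $\alpha$ are $\alpha\ell_1,\ldots,\alpha\ell_{r-1}$, and these are facets of $X_1$.

\medskip\noindent\emph{Step 2: Produce the facet $\alpha\beta$ early.}
Let $q$ be a new vertex, and let $V_2=(q\alpha\ell_1,\ldots,q\alpha\ell_r)$, where
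\[
\tau(q\alpha\ell_j)=q\,\tau(\ell_j)\quad\text{for $j<r$},
\qquad\text{and}\qquad
\tau(q\alpha\ell_r)=\beta.
\]
All of these have index at most $i$.
We claim that $V_2$ is a clean sequence from $X_1$, during which the link of $q\alpha$ follows $N$.

For $j<r$, the lower facets of $q\alpha\ell_j$ are $\alpha\ell_j$, which is a facet of $X_1$ that has not yet been used, and the simplices $q\alpha(\ell_j-v)$ for $v\in\tau(\ell_j)$, which are present by induction on $j$.
The face $q\,\tau(\ell_j)$ has not occurred before, because $q$ is new and $N$ is clean.
Just before the last move, the link of $q\alpha$ is $\partial\beta$, so the lower facets of this move are present as well.
Since $pR_1\cdot\mu$ is clean, $\beta$ is not a face of $X_1$, and so it is not contained in any $q\alpha\ell_j$ with $j<r$.
This proves the claim.

The triangulation $X_2$ at which $V_2$ ends is obtained from $X_1$ by deleting $\alpha\ell_1,\ldots,\alpha\ell_{r-1}$, and inserting $\alpha\beta$ together with
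\begin{equation}\label{eq:newFacets}
q(\alpha-v)\ell_j\qquad\text{for all $v\in\alpha$ and $1\leqslant j\leqslant r$.}
\end{equation}
No move of $V_2$ contains $p$, so $\lk_{X_2}p=\lk_{X_1}p$.

\medskip\noindent\emph{Step 3: Build the new growth.}
The link sequence of $p$ in $pR_1\cdot\mu$ consists of $R_1$ followed by the move $\alpha\beta$.
It runs from $\lk_{X_1}p$ to $\lk_Yp$, and neither of these contains $\alpha$.
Apply Lemma~\ref{lem:subdivide} to subdivide this sequence at $\alpha$, using $q$ as the subdividing vertex, and call the result $R'$.
The simplices of $R'$ are those of $R_1$ that do not contain $\alpha$, together with those in~\eqref{eq:newFacets}.
All of them are facets of $X_2$, so Observation~\ref{obs:growth} shows that $pR'$ is a growth from $X_2$.

After $pR'$, the link of $p$ is $\lk_Yp$.
The facets that avoid $p$ are $\alpha\beta$, and those facets of $X_1$ that avoid $p$ and do not appear in $R_1$.
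The same is true after $pR_1\cdot\mu$.
Hence $pR'$ ends at $Y$.

Put $V=V_1\cdot V_2$.
The faces created by $pR'$ contain $p$, so they lie neither in $X_1$ nor in a move of $V_2$; thus, $V_2\cdot pR'$ is clean.
By Observation~\ref{obs:clean}\ref{clean:faces}, every face of the trace of $V_1$ outside $X_1$ contains $p\alpha$, whereas no move of $V_2\cdot pR'$ contains $p\alpha$.
Therefore, $V\cdot pR'$ is a clean sequence from $X$ to $Y$.

\medskip\noindent\emph{Step 4: Exhibit the exchanges.}
The simplices of $V\cdot pR'$ are obtained from those of $pR\cdot\mu$ by deleting $p\alpha\ell$ for all $\ell\in D$, and inserting
\begin{equation}\label{eq:inserted}
p\alpha\ell\quad\text{for all $\ell\in C$},
\qquad\text{and}\qquad
q(p\alpha-v)\ell\quad\text{for all $v\in p\alpha$ and $\ell\in N$}.
\end{equation}
(In the second family, $v=p$ gives the moves of $V_2$.)
Let $\ell$ run through the clean sequence $\rev{N}=\rev{D}\cdot C$, and write $\rho(\ell)$ for the face that $\ell$ creates in $\rev{N}$.
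For each $\ell$ in turn, perform the exchange $G=qp\alpha\ell$ with
\[
\tau(G)=q\,\rho(\ell)\quad\text{if $\ell\in D$},
\qquad\text{and}\qquad
\tau(G)=\rho(\ell)\quad\text{if $\ell\in C$}.
\]
The facets of $G$ behave as follows:
\begin{itemize}
\item The facet $qp\alpha(\ell-v)$ is lower if $v\in\rho(\ell)$, and upper otherwise.
So the simplices of our set that contain $qp\alpha$ follow the sequence $\rev{N}$: each one is present when it is needed, and none is left at the end.
\item The facet $p\alpha\ell$ is lower if $\ell\in D$, and upper if $\ell\in C$.
\item The facets $q(p\alpha-v)\ell$ are all upper.
\end{itemize}
Thus, these exchanges can be performed, and they make exactly the deletions and the insertions~\eqref{eq:inserted} described above.
Each has index at most $|\ell|=i+1$.
Each $\tau(G)$ contains a new vertex, either because it contains $q$ or because $C$ is a filling.
Finally, $\tau(G)$ is not contained in an earlier exchange, because $\rev{N}$ is clean.
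\end{proof}

We can now run the induction, in the stronger form promised earlier.

\begin{proposition}\label{prop:sort}
For every $t\geqslant-1$, every clean sequence of Pachner moves, in any dimension, has a $t$-sorted $(t+1)$-refinement.
\end{proposition}

\begin{proof}
We use induction on $t$.
Every sequence is $(-1)$-sorted, so let $t\geqslant0$ and assume the statement for $t-1$.
Let $w$ be a clean sequence of Pachner moves in dimension $n$.
Call a move \textbf{low} if its index is at most $t$, and \textbf{high} otherwise.
Call a high move \textbf{misplaced} if some low move comes after it.
It suffices to show that if $w$ has a misplaced move, then it has a $(t+1)$-refinement with fewer misplaced moves.

Let $\nu$ be the last misplaced move.
It is followed by low moves $\mu_1,\ldots,\mu_k$, and after these there are only high moves.
The index of $\nu$ is greater than $t$, so $t<n$, and $\nu$ is a growth at any vertex $p\in\tau(\nu)$.
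Apply Lemma~\ref{lem:pass} to carry this growth past $\mu_1$, then carry the resulting growth past $\mu_2$, and so on.
By Observation~\ref{obs:substitute}, this gives a $(t+1)$-refinement of $w$ in which $\nu,\mu_1,\ldots,\mu_k$ have been replaced with some low moves followed by a single growth $pR$.

By the inductive hypothesis, $R$ has a $(t-1)$-sorted $t$-refinement $R'$.
By Lemma~\ref{lem:lift} and Observation~\ref{obs:substitute}, we may replace $pR$ with $V\cdot pR'$, where all moves of $V$ are low.
Passing from $R'$ to $pR'$ raises every index by one, so $pR'$ is $t$-sorted.

Altogether, we have replaced $\nu,\mu_1,\ldots,\mu_k$ with some low moves followed by some high moves, and we have left the rest of $w$ alone.
None of the inserted moves is misplaced, so the number of misplaced moves has gone down.
\end{proof}

\thmSorted*

\begin{proof}
Lemma~\ref{lem:cleanExists} gives a clean sequence from $A$ to a copy of $B$, and Proposition~\ref{prop:sort} gives a $t$-sorted sequence with the same ends.
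\end{proof}

\thmUnimodal*

\begin{proof}
When $n=0$, no move changes the size.
When $n\geqslant1$, apply Theorem~\ref{thm:sorted} with $t=\lceil n/2\rceil-1$.
A move of index $i$ increases the size exactly when $i\leqslant t$.
\end{proof}

We end this section with the limits of the method.
The proof is constructive, but we have made no attempt to bound the length of the resulting sequence.
It also relies on $p$ occurring at most once in each simplex, which fails for the one-vertex triangulations studied in~\cite{BurtonHe}.
Lastly, it handles one threshold at a time: sorting at a second threshold introduces moves of many different indices, and may undo the first sorting.
We leave the following open.

\begin{conjecture}\label{conj:fullySorted}
For any two PL homeomorphic closed triangulations $A$ and $B$, there is a sequence of Pachner moves from $A$ to a copy of $B$ in which the indices never decrease.
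\end{conjecture}

\section{Consequences}\label{sec:consequences}

In this section, all triangulations are closed, have dimension $n\geqslant1$, and are considered up to isomorphism.

A move of index $i$ changes the number of $j$-dimensional faces by
\[
\binom{n+1-i}{n+1-j}-\binom{i+1}{n+1-j},
\]
which is non-negative for $i\leqslant n/2$ and non-positive for $i\geqslant n/2$.
So along the sequence of Theorem~\ref{thm:unimodal}, all the face numbers are unimodal, with a common peak.
Call $X$ an \textbf{enlargement} of $A$ if it is obtained from $A$ by moves of index at most $n/2$.

\begin{corollary}\label{cor:directed}
Any finitely many triangulations of a closed PL manifold $\mathcal{M}$ have a common enlargement.
Moreover, $\mathcal{M}$ has triangulations $X_1,X_2,\ldots$, each an enlargement of the one before, such that every triangulation of $\mathcal{M}$ has some $X_j$ as an enlargement.
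\end{corollary}

\begin{proof}
For two triangulations, take the peak of a unimodal sequence; the descent, read backwards, consists of moves of index at most $n/2$.
The general case follows by induction.
For the second statement, list the triangulations of $\mathcal{M}$ as $A_1,A_2,\ldots$, put $X_1=A_1$, and let $X_{j+1}$ be a common enlargement of $X_j$ and $A_{j+1}$.
\end{proof}

To obtain an invariant from Pachner's theorem, we need a quantity that is unchanged by every move.
With Corollary~\ref{cor:directed}, an inequality for the moves of index at most $n/2$ is enough.

\begin{corollary}\label{cor:invariant}
Let $f$ be a real-valued function on $n$-dimensional triangulations that does not decrease under moves of index at most $n/2$.
Then the supremum of $f$ over all enlargements of $A$ depends only on the PL homeomorphism type of $A$.
\end{corollary}

\begin{proof}
Let $B$ be PL homeomorphic to $A$.
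If $X$ is an enlargement of $A$, then $X$ and $B$ have a common enlargement $Z$, and $f(X)\leqslant f(Z)$.
So the supremum for $A$ is at most the supremum for $B$, and the same holds with $A$ and $B$ exchanged.
\end{proof}

The other thresholds show that the moves of index at most $k$ already produce every possible $k$-skeleton, as a subcomplex.
Following Bagchi and Datta~\cite{BagchiDatta2013}, call a sphere \textbf{$k$-stellated} if it is obtained from the boundary of a simplex by moves of index less than $k$.
The $1$-stellated spheres are the stacked spheres.

\begin{corollary}\label{cor:skeleton}
Let $A$ and $B$ be PL homeomorphic, and let $0\leqslant k<n$.
Then moves of index at most $k$ take $B$ to a triangulation that contains the $k$-skeleton of $A$.
In particular, the $k$-skeleton of any PL $n$-sphere is contained in a $(k+1)$-stellated $n$-sphere.
Furthermore, every PL $n$-sphere has an enlargement that is $\lceil n/2\rceil$-stellated.
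\end{corollary}

\begin{proof}
Take a $k$-sorted sequence from $B$ to $A$, and let $X$ be the triangulation reached after the moves of index at most $k$.
The remaining moves introduce only faces of dimension greater than $k$, so $X$ contains the $k$-skeleton of $A$.
For spheres, let $B$ be the boundary of a simplex, so that $X$ is $(k+1)$-stellated.
When $k=\lceil n/2\rceil-1$, the remaining moves read backwards have index at most $n/2$, so $X$ is an enlargement of $A$.
\end{proof}

\end{document}
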